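\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}

\begin{document}
\title{Sharp upper bounds for the first eigenvalue of the Laplacian in every conformal class on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The method of Hersch, Yang--Yau and Li--Yau bounds the first eigenvalue of a surface in terms of its area and conformal class. The optimal bound is known only for special classes. We find it for every conformal class on the torus. Outside the one-parameter family of classes treated by El Soufi, Ilias and Ros, the maximal metric is unique up to scaling and translation, is not flat, and has a Lam\'e potential as its conformal factor. Nadirashvili's theorem on the equilateral torus follows as a corollary.
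\end{abstract}

\section{Introduction and main results}

For a closed Riemannian surface $(M,g)$ write $\lambda_1(M,g)$ for the smallest positive eigenvalue of the Laplace--Beltrami operator, and consider the scale-invariant quantity
$$
\Lambda_1(M,g)=Area_g(M)\,\lambda_1(M,g).
$$
Upper bounds for $\Lambda_1$ were obtained by Hersch~\cite{Hersch} on the sphere, by Yang and Yau~\cite{YY} on orientable surfaces, and by Li and Yau~\cite{LY} and Karpukhin~\cite{Ka} on non-orientable ones. Each of these arguments works inside one conformal class $c$, and so estimates the first conformal eigenvalue $\sup_{g\in c}\Lambda_1(M,g)$. It is natural to ask for the exact value of this supremum.

The supremum is always attained, possibly on a metric with conical singularities, and maximal metrics come from harmonic maps to spheres~\cite{NS,Petrides,KNPP}. The value is known when $c$ contains a metric minimally immersed in a sphere by first eigenfunctions~\cite{LY,MR,EI}; this covers $\mathbb{S}^2$ and $\mathbb{RP}^2$. See also~\cite{Ros} for recent work on very symmetric classes. To our knowledge, it has not been found for all conformal classes on any surface with a non-trivial moduli space. In this paper we do so for the torus.

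Every conformal class on the torus is represented by the metric $g_0=dx^2+dy^2$ on
$$
\TT_{a,b}=\mathbb{R}^2/\langle(2\pi,0),(2\pi a,2\pi b)\rangle,\qquad 0\leqslant a\leqslant\tfrac12,\quad b>0,\quad a^2+b^2\geqslant1,
$$
and $\Lambda_1(\TT_{a,b},g_0)=4\pi^2/b$. El Soufi, Ilias and Ros~\cite{EIR} proved that $g_0$ is maximal in its class if $a^2+b^2=1$. For the remaining classes there are numerical results of Kao, Lai and Osting~\cite{KLO}. Recently Morozov~\cite{Morozov} used $\mathbb{S}^1$-equivariant harmonic maps to $\mathbb{S}^3$ to construct critical metrics in these classes which are better than the flat one.

For $0<\kappa<1$ let $\sn$, $\cn$, $\dn$ be the Jacobi functions and $K$, $E$ the complete elliptic integrals of modulus $\kappa$. For $\lambda\in[\kappa^2,1]\cup[1+\kappa^2,\infty)$ set
\begin{equation}
\label{Theta}
\Theta(\lambda)=\int_0^{2K}\frac{\sqrt{(\lambda-\kappa^2)(\lambda-1)(\lambda-1-\kappa^2)}}{|\lambda-1-\kappa^2+\kappa^2\sn^2s|}\,ds,
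\end{equation}
with the values at the endpoints defined by continuity. This function increases from $0$ to $\pi$ on the first interval and from $\pi$ to $\infty$ on the second. Define $\nu=\nu(\kappa,a)\in[\kappa^2,1]$ and $\mu=\mu(\kappa)>1+\kappa^2$ by
$$
\Theta(\nu)=2\pi a,\qquad \Theta(\mu)=2\pi.
$$

\begin{theorem}
\label{MainTheorem}
Let $a^2+b^2>1$. There is a unique $\kappa\in(0,1)$ such that $K^2(\mu-\nu)=\pi^2b^2$. For this $\kappa$, every metric $g$ conformal to $g_0$ satisfies
\begin{equation}
\label{main}
\Lambda_1(\TT_{a,b},g)\leqslant\Lambda(a,b):=\frac{4K}{b}\bigl((\mu-2)K+2E\bigr).
\end{equation}
Equality holds if and only if, up to scaling and translation,
\begin{equation}
\label{metric}
g=\Bigl(\mu-2\kappa^2\sn^2\frac{Ky}{\pi b}\Bigr)(dx^2+dy^2).
\end{equation}
\end{theorem}

\begin{remark}
The proof applies to $g=\rho g_0$ for any bounded measurable $\rho\geqslant0$ with positive integral. In particular, maximal metrics in these classes have no conical singularities.
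\end{remark}

The metrics~(\ref{metric}) come from equivariant harmonic maps of the kind studied in~\cite{Morozov}, and we claim no novelty for their construction. What is new is inequality~(\ref{main}) and its equality case, which assume no symmetry of $g$. We also describe the dependence of the bound on $b$.

\begin{theorem}
\label{monotone}
For fixed $a$, the function $\Lambda(a,b)$ is strictly decreasing in $b$, and
$$
\frac{4\pi^2}{b}<\Lambda(a,b)<\frac{4\pi^2}{\sqrt{1-a^2}}.
$$
It tends to the right-hand side as $b\to\sqrt{1-a^2}$.
\end{theorem}

Linear maps between nearby tori $\TT_{a,b}$ are almost isometric, so the first conformal eigenvalue is continuous in $(a,b)$. Hence the two theorems also give its value $4\pi^2/b$ on the arc $a^2+b^2=1$. They imply Nadirashvili's inequality $\Lambda_1\leqslant8\pi^2/\sqrt3$ for all metrics on the torus~\cite{Nadirashvili}, without any use of the existence theory. Furthermore, by~\cite[Theorem 1.2]{GKL} and the sharpness statement there, $\Lambda(a,b)$ is the supremum of the first perimeter-normalized Steklov eigenvalue over smooth domains in $(\TT_{a,b},[g_0])$.

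Our test maps form a four-parameter family of maps to $\mathbb{S}^3$. Two parameters are M\"obius transformations, as in the argument of Hersch. The other two come from a mountain pass problem for loops in $\mathbb{S}^3$. The idea of going beyond the M\"obius orbit of a single map is taken from the min-max characterization of conformal eigenvalues by Karpukhin and Stern~\cite{KS}, although we do not use their results. The main step is Lemma~\ref{key}, which shows that the M\"obius parameters cannot raise the mountain pass level.

The family is introduced in Section~\ref{test}, and a rearrangement of loops in Section~\ref{prelim}. In Section~\ref{lame} we collect facts about the Lam\'e equation and reduce inequality~(\ref{main}) to Proposition~\ref{prop}. Critical loops are studied in Section~\ref{critical}, and the proposition is proved in Section~\ref{final}. Section~\ref{equality} contains the equality case and the proof of Theorem~\ref{monotone}.

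\section{Conformal test maps}
\label{test}

From now on $a^2+b^2>1$, $\alpha=2\pi a$ and $T=2\pi b$. Note that
\begin{equation}
\label{moduli}
0\leqslant\alpha\leqslant\pi,\qquad \frac{\alpha}{T}\leqslant\frac1{\sqrt3},\qquad e_0:=\frac{4\pi^2}{T}<e_1:=T+\frac{\alpha^2}{T}.
\end{equation}
Let $\LL$ be the Hilbert manifold of $H^1_{loc}$ maps $\gamma=(z,h)\colon\mathbb{R}\to\mathbb{S}^3\subset\mathbb{C}^2$ with
$$
z(y+T)=e^{i\alpha}z(y),\qquad h(y+T)=h(y),
$$
endowed with the metric of $H^1(0,T)$. We call its elements loops, and always write $u=|z|^2$. Integrals in $y$ are over one period. A loop defines a map
$$
\Phi_\gamma\colon\TT_{a,b}\to\mathbb{S}^3,\qquad\Phi_\gamma(x,y)=\bigl(z(y)e^{-ix},h(y)\bigr),
$$
and $|d\Phi_\gamma|^2=u+|\gamma'|^2$.

For $w\in\mathbb{C}$ with $t=|w|^2<1$ consider the M\"obius transformation of $\mathbb{S}^3$
$$
G_w(Z,H)=\frac{1}{1+\langle w,Z\rangle}\Bigl(\sqrt{1-t}\,Z+w+\frac{\langle w,Z\rangle\,w}{1+\sqrt{1-t}},\ \sqrt{1-t}\,H\Bigr),
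$$
where $\langle\cdot,\cdot\rangle$ is the real inner product. It multiplies the round metric by $(1-t)(1+\langle w,Z\rangle)^{-2}$. The mean value of this factor along a circle $y=\mathrm{const}$ of $\Phi_\gamma$ is
$$
m_t(u)=\frac1{2\pi}\int_0^{2\pi}\frac{(1-t)\,dx}{(1+\sqrt{tu}\cos x)^2}=\frac{1-t}{(1-tu)^{3/2}}.
$$
Therefore
\begin{equation}
\label{energy}
\int_{\TT_{a,b}}|d(G_w\circ\Phi_\gamma)|^2\,dxdy=2\pi\EE_t(\gamma),\qquad
\EE_t(\gamma):=\int m_t(u)\bigl(u+|\gamma'|^2\bigr)dy.
\end{equation}
The functional $\EE_t$ is invariant under the shifts
$$
(S_\tau\gamma)(y)=\bigl(e^{i\alpha\tau/T}z(y-\tau),\,e^{2\pi i\tau/T}h(y-\tau)\bigr),\qquad\tau\in\mathbb{R}/T\mathbb{Z}.
$$
The loops $\gamma_\circ=(0,e^{2\pi iy/T})$ and $\gamma_\bullet=(0,-1)$ are critical points of every $\EE_t$, with critical values $(1-t)e_0$ and $0$. The first one is fixed by all shifts.

\begin{definition}
A sweepout over $[0,t_0]$ is a continuous family $\gamma_{t,s}\in\LL$, $(t,s)\in[0,t_0]\times[0,1]$, with $\gamma_{t,0}=\gamma_\circ$ and $\gamma_{t,1}=\gamma_\bullet$.
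\end{definition}

\begin{lemma}
\label{balance}
For every $g=\rho g_0$ there is $t_0\in(0,1)$ with the following property. For any sweepout over $[0,t_0]$ one can find $w$, $s$, $\tau$ with $t=|w|^2\leqslant t_0$ such that $G_w\circ\Phi_{S_\tau\gamma_{t,s}}$ has mean zero with respect to $dv_g$. Consequently,
$$
\Lambda_1(\TT_{a,b},g)\leqslant2\pi\max_{t,s}\EE_t(\gamma_{t,s}).
$$
\end{lemma}
\begin{proof}
Put $\zeta=se^{2\pi i\tau/T}$ and let $(A_1,A_2)\in\mathbb{C}^2$ be the mean value of the map in the statement. Since $S_\tau\gamma_\circ=\gamma_\circ$, this is a continuous function of $(w,\zeta)$ on the bidisk $|w|^2\leqslant t_0$, $|\zeta|\leqslant1$. For $|\zeta|=1$ the map is constant and $A_2=-\sqrt{1-t}\,\zeta$.

Now let $|w|=r=\sqrt{t_0}$. The component of $G_w(Z,H)$ in the direction of $(w,0)$ equals $(r+Z_1)/(1+rZ_1)$, where $Z_1=\langle w,Z\rangle/r$. This expression increases with $Z_1$, and for any loop $Z_1\geqslant-|\cos(x-x_0(y))|$ with some $x_0(y)$. Hence
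$$
1-\frac{\langle A_1,w\rangle}{r}\leqslant\frac{T\|\rho\|_\infty}{Area_g(\TT_{a,b})}\int_0^{2\pi}\Bigl(1-\frac{r-|\cos x|}{1-r|\cos x|}\Bigr)dx.
$$
The right-hand side tends to $0$ as $r\to1$. So we can fix $t_0$, depending only on $g$, such that $\langle A_1,w\rangle>0$ for $|w|^2=t_0$.

On the boundary of the bidisk, the linear homotopy from $(A_1,-A_2)$ to $(w,\zeta)$ does not vanish. Thus $(A_1,A_2)$ has a zero. To finish, use the four coordinates of the corresponding map as test functions, and apply~(\ref{energy}) and the conformal invariance of the Dirichlet integral.
\end{proof}

\section{Preliminaries}
\label{prelim}

For a loop $\gamma$ define $\varphi\in[0,\pi/2]$ by $|z|=\cos\varphi$, $|h|=\sin\varphi$, and abbreviate $m=m_t(u)$. Where $z$ or $h$ does not vanish, we write $z=\cos\varphi\,e^{i\xi}$ and $h=\sin\varphi\,e^{i\theta}$. The integrand of $\EE_t$ is
\begin{equation}
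\label{split}
mu+m\varphi'^2+mu\,\xi'^2+m(1-u)\theta'^2,
\end{equation}
where a phase term is read as zero on the zero set of the corresponding component. Put
$$
I_z=\int\frac{dy}{mu},\qquad I_h=\int\frac{dy}{m(1-u)}.
$$
Since $\varphi$ is $\frac12$-H\"older, $I_z=\infty$ exactly when $z$ has a zero, and similarly for $I_h$.

\begin{definition}
\label{mon}
A loop is $t$-monotone if the following conditions hold.
\begin{itemize}
\item[1)] The function $\varphi$ is even and non-decreasing on $[0,T/2]$.
\item[2)] If $z$ has no zeros, then $\xi(0)=0$ and $\xi'=\alpha/(I_z\,mu)$. Otherwise $z=\cos\varphi$ on $[-T/2,T/2]$.
\item[3)] Either $h=-\sin\varphi$ (type $0$), or $h$ has no zeros, $\theta(0)=0$ and $\theta'=2\pi/(I_h\,m(1-u))$ (type $1$).
\end{itemize}
\end{definition}

Such a loop is determined by $\varphi$ and its type $\varepsilon\in\{0,1\}$, and
\begin{equation}
\label{reduced}
\EE_t(\gamma)=\int m(u+\varphi'^2)\,dy+\frac{\alpha^2}{I_z}+\varepsilon\,\frac{4\pi^2}{I_h}.
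\end{equation}
The loops $\gamma_\circ$ and $\gamma_\bullet$ are $t$-monotone for every $t$.

\begin{lemma}
\label{rearr}
There is a continuous map $[0,1)\times\LL\to\LL$, $(t,\gamma)\mapsto R_t\gamma$, such that $R_t$ is a retraction onto the set of $t$-monotone loops and $\EE_t(R_t\gamma)\leqslant\EE_t(\gamma)$.
\end{lemma}
\begin{proof}
Let $\varphi^*$ be the even periodic rearrangement of $\varphi$ which is non-decreasing on $[0,T/2]$. Let $R_t\gamma$ be the $t$-monotone loop determined by $\varphi^*$. We take it of type $1$ if $h$ has no zeros and has non-zero winding number, and of type $0$ otherwise. Clearly $R_t$ fixes $t$-monotone loops.

Rearrangement preserves $\int mu\,dy$, $I_z$ and $I_h$. It does not increase $\int m\varphi'^2dy$, by the P\'olya--Szeg\H{o} inequality applied to $\int_0^\varphi\sqrt{m_t(\cos^2\psi)}\,d\psi$. If $z$ has no zeros, the increment of $\xi$ over a period is congruent to $\alpha$ modulo $2\pi$, so its absolute value is at least $\alpha$. The Cauchy--Schwarz inequality then gives $\int mu\,\xi'^2dy\geqslant\alpha^2/I_z$. The term with $\theta$ is treated in the same way. By~(\ref{reduced}), the energy does not increase.

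It remains to check continuity. The map $\gamma\mapsto\varphi$ is continuous in $H^1$. By Coron's theorem~\cite{Coron}, symmetric decreasing rearrangement is continuous on non-negative functions in $H^1(\mathbb{R})$. Cut the circle at a maximum point of $\varphi$, and apply this theorem to $\max\varphi-\varphi$ extended by zero. Along a convergent sequence of functions the maximum points subconverge to a maximum point of the limit, so $\varphi\mapsto\varphi^*$ is continuous in $H^1$.

Let $(t_n,\gamma_n)\to(t,\gamma)$. If $h$ has no zeros, the type is eventually constant, and $I_h$ and the second components converge. If $h$ has a zero, then $I_{h_n}\to\infty$ by Fatou's lemma. In that case, at every $y\in(0,T/2]$ with $\varphi^*(y)>0$, the phases of those $R_{t_n}\gamma_n$ which have type $1$ satisfy
$$
\theta_n(y)=\pi-\frac{2\pi}{I_{h_n}}\int_y^{T/2}\frac{dy}{m_{t_n}(\cos^2\varphi_n^*)\sin^2\varphi_n^*}\to\pi.
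$$
The phases are odd, so the second components tend pointwise to $-\sin\varphi^*$. Similarly, if $z$ has a zero, then $I_{z_n}\to\infty$ and $\xi_n\to0$ at all points of $(-T/2,T/2)$ where $\cos\varphi^*>0$. In all cases $R_{t_n}\gamma_n\to R_t\gamma$ pointwise, and the energies~(\ref{reduced}) converge. This implies convergence in $H^1$.
\end{proof}

We also need the Palais--Smale condition.

\begin{lemma}
\label{PS}
Suppose that $t_n\to t<1$, that $\EE_{t_n}(\gamma_n)$ is bounded and that $\|\nabla\EE_{t_n}(\gamma_n)\|\to0$. Then a subsequence of $\gamma_n$ converges in $\LL$ to a critical point $\gamma$ of $\EE_t$. If each $\gamma_n$ is $t_n$-monotone, then $\gamma$ is $t$-monotone.
\end{lemma}
\begin{proof}
We may assume that $\gamma_n\to\gamma$ uniformly and weakly in $H^1$. The component of $\gamma_n-\gamma$ tangent to $\mathbb{S}^3$ along $\gamma_n$ is bounded in $H^1$ and tends to zero uniformly. Evaluating $d\EE_{t_n}$ on it gives $\int m_{t_n}(u_n)\langle\gamma_n',\gamma_n'-\gamma'\rangle\,dy\to0$. Hence the convergence is strong. The last claim follows from the continuity of $R$.
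\end{proof}

\section{Some facts about the Lam\'e equation}
\label{lame}

We recall the classical description of the equation
\begin{equation}
\label{Lame}
-f''+2\kappa^2\sn^2(s)f=\lambda f.
\end{equation}
See~\cite[Chapter XXIII]{WW} for Hermite's solution and~\cite{Eastham} for Floquet theory. A non-zero bounded solution exists exactly when $\lambda\in[\kappa^2,1]\cup[1+\kappa^2,\infty)$. For such $\lambda$ there is a solution $f_\lambda$ with $f_\lambda(0)\geqslant0$ and
\begin{equation}
\label{Hermite}
|f_\lambda|^2=|\lambda-1-\kappa^2+\kappa^2\sn^2s|,\qquad f_\lambda(s+2K)=e^{i\Theta(\lambda)}f_\lambda(s).
\end{equation}
At $\lambda=\kappa^2$, $1$, $1+\kappa^2$ it equals $\dn$, $\kappa\cn$, $\kappa\sn$ respectively, and it spans the space of bounded solutions. For other $\lambda$ its argument has as derivative the integrand of~(\ref{Theta}). The function $\Theta$ is the rotation number, that is, $\pi$ times the mean number of zeros of a real solution per period.

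It follows that $\nu$ is the lowest eigenvalue of the problem $f(s+2K)=e^{i\alpha}f(s)$, and it is simple. The periodic spectrum begins with $\kappa^2<\mu=\mu$, and the next eigenvalue is larger than $\mu$.

We rescale the period to $T$. Put $\omega=2K/T$ and let $p=p_\kappa$ be the function $2\omega^2\kappa^2\sn^2(\omega y)$ minus its mean value $2\omega^2(1-E/K)$. By~\cite[22.11.13]{DLMF},
\begin{equation}
\label{Fourier}
p(y)=-\frac{16\pi^2}{T^2}\sum_{n\geqslant1}\frac{nq^n}{1-q^{2n}}\cos\frac{2\pi ny}{T},
\end{equation}
where the nome $q\in(0,1)$ satisfies $dq/d\kappa>0$. The eigenvalues of $-d^2/dy^2+p$ corresponding to $\mu$ and $\nu$ are
$$
\hat\mu=\omega^2(\mu-2+2E/K),\qquad\hat\nu=\omega^2(\nu-2+2E/K).
$$
The equation for $\kappa$ in Theorem~\ref{MainTheorem} reads $\hat\mu-\hat\nu=1$.

\begin{lemma}
\label{kappa}
One has $d\hat\mu/d\kappa>0>d\hat\nu/d\kappa$. The equation $\hat\mu-\hat\nu=1$ has a unique solution $\kappa$. For this solution $e_*:=T\hat\mu$ satisfies $e_0<e_*<e_1$ and $2\pi e_*=\Lambda(a,b)$.
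\end{lemma}
\begin{proof}
Both eigenvalues have constant multiplicity, so they are smooth in $\kappa$. Their derivatives equal $\int(\partial_\kappa p)|f|^2dy$, where $f$ is any corresponding eigenfunction of unit norm. By~(\ref{Hermite}) we may take $|f|^2=1/T+\beta p$, with $\beta>0$ for $\hat\mu$ and $\beta<0$ for $\hat\nu$. So the derivative is $\frac\beta2\,\partial_\kappa\int p^2dy$, and $\partial_\kappa\int p^2dy>0$ by~(\ref{Fourier}).

As $\kappa\to0$ we have $p\to0$, so $\hat\mu\to4\pi^2/T^2$ and $\hat\nu\to\alpha^2/T^2$. Thus $\hat\mu-\hat\nu\to(1-a^2)/b^2<1$. As $\kappa\to1$ we have $\hat\mu-\hat\nu\geqslant\omega^2\kappa^2\to\infty$. This gives a unique solution, and for it $4\pi^2/T^2<\hat\mu=1+\hat\nu<1+\alpha^2/T^2$. The last identity follows from the definitions.
\end{proof}

For this value of $\kappa$ set $V_*=\hat\mu-p=\omega^2(\mu-2\kappa^2\sn^2(\omega y))$. This function is positive because $\mu>1+\kappa^2$, and $V_*g_0$ is a constant multiple of the metric~(\ref{metric}).

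\begin{lemma}
\label{attained}
One has $\Lambda_1(\TT_{a,b},V_*g_0)=\Lambda(a,b)$.
\end{lemma}
\begin{proof}
The area equals $2\pi T\hat\mu=\Lambda(a,b)$. To prove that $\lambda_1=1$, we show that $\Delta_{g_0}-V_*$ has exactly one negative eigenvalue and a non-trivial kernel. On functions $e^{-ijx}f(y)$, where $f(y+T)=e^{ij\alpha}f(y)$, it acts as $-d^2/dy^2+p+j^2-\hat\mu$.

For $j=0$ there is one negative eigenvalue, and the next one is zero. For $j=\pm1$ the lowest eigenvalue is $\hat\nu+1-\hat\mu=0$. Let $\hat\nu_0$ be the lowest periodic eigenvalue of $-d^2/dy^2+p$. Multiplying its eigenfunction by $e^{i\alpha y/T}$ gives $\hat\nu\leqslant\hat\nu_0+1/3$. Since $|f|$ is periodic and $||f|'|\leqslant|f'|$, for $|j|\geqslant2$ the operator is bounded below by $\hat\nu_0+4-\hat\mu\geqslant8/3$.
\end{proof}

In view of Lemma~\ref{balance}, inequality~(\ref{main}) is a consequence of the following statement.

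\begin{proposition}
\label{prop}
For every $t_0\in(0,1)$ and $L\in(e_*,e_1)$ there is a sweepout over $[0,t_0]$ such that each $\gamma_{t,s}$ is $t$-monotone and $\EE_t(\gamma_{t,s})\leqslant L$.
\end{proposition}

\section{Critical loops}
\label{critical}

Let $\gamma$ be a $t$-monotone critical point of $\EE_t$. It is real analytic. By the Euler--Lagrange equations, each of $z$ and $h$ solves an equation of the form $(mf')'+Wf=0$ with a smooth real function $W$. In particular, each has only simple zeros unless it vanishes identically. The quantities
$$
P=m\operatorname{Im}(\bar zz'),\qquad J=m\operatorname{Im}(\bar hh'),\qquad C=m(|\gamma'|^2-u)
$$
are constant, and $P,J\geqslant0$ by Definition~\ref{mon}. Put $U=mu$; this is a strictly increasing function of $u$. Where $0<u<1$, we have
\begin{equation}
\label{first}
m\varphi'^2=U+C-\frac{P^2}{U}-\frac{J^2}{m(1-u)}.
\end{equation}
If $z$ has a zero and $z\not\equiv0$, then evaluation at this zero gives
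\begin{equation}
\label{zero}
P=0,\qquad C>0.
\end{equation}

\begin{lemma}
\label{list}
Suppose that $0<\EE_t(\gamma)<e_1$. Then either $\gamma=\gamma_\circ$, or $\gamma$ has type $1$ and $\varphi$ is non-constant.
\end{lemma}
\begin{proof}
First let $\varphi$ be constant, and let $\varepsilon$ be the type. Then
$$
\EE_t(\gamma)=m_t(u)\bigl(ue_1+\varepsilon(1-u)e_0\bigr).
$$
By~(\ref{moduli}) this has positive derivative in $u$, so criticality forces $u=0$ or $u=1$. If $u=1$, the energy is at least $e_1$. If $u=0$, then $\gamma$ is $\gamma_\circ$ or $\gamma_\bullet$, and the latter has zero energy.

Now let $\varphi$ be non-constant and suppose that the type is $0$. Then $J=0$. Since $h\leqslant0$ can have only simple zeros, it has none. Thus $0<\varphi(0)<\pi/2$ and $\varphi'(0)=0$. If $z$ has a zero, then~(\ref{first}) at $y=0$ contradicts~(\ref{zero}). Otherwise $U+C-P^2/U$ vanishes both at $y=0$ and at $y=T/2$. This is impossible, because the expression is strictly increasing in $U$.
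\end{proof}

The next lemma uses the fact that $\theta$ advances by a full turn during a single oscillation of $\varphi$.

\begin{lemma}
\label{turn}
If $\gamma$ has type $1$ and $\varphi$ is non-constant, then $C>\frac{2}{\sqrt3}P$.
\end{lemma}
\begin{proof}
Assume that $C\leqslant\frac2{\sqrt3}P$. By~(\ref{zero}), $z$ has no zeros, so $0<\varphi<\pi/2$. Also $J>0$. Introduce
$$
X=\frac1{\cos\varphi},\qquad Y=\frac1U=\frac{(X^2-t)^{3/2}}{(1-t)X},\qquad D=1+CY-P^2Y^2,\qquad F=\frac{Y}{\sqrt D}.
$$
By~(\ref{first}), $D>0$ on the range of $\gamma$.

{\bf Step 1.} We claim that $d^2F/dX^2>0$ on this range. We have $Y_X>0$, and with $\sigma=t/X^2$ a direct computation gives
\begin{equation}
\label{Y}
\frac{YY_{XX}}{Y_X^2}=\frac{2-\sigma+2\sigma^2}{(2+\sigma)^2}>\frac14.
\end{equation}
The inequality is equivalent to $7\sigma^2-8\sigma+4>0$, which always holds. Next put $k=CY$ and $l=P^2Y^2$, so that $D=1+k-l$ and $k>-1$. Then $F_Y=(1+k/2)D^{-3/2}>0$ and
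$$
\frac{YF_{YY}}{F_Y}=\frac{k}{2+k}-\frac32\,\frac{k-2l}{1+k-l}.
$$
If $k\leqslant0$, then $D\leqslant1$ and the right-hand side is at least $k-\frac32k\geqslant0$. If $k>0$ and $k\leqslant2l$, it is positive. In the remaining case $k>2l$ we have $D\geqslant1$. Our assumption gives $l\geqslant\frac34k^2$, so $k-2l\leqslant k-\frac32k^2\leqslant\frac16$. Thus $YF_{YY}/F_Y\geqslant-\frac14$ in all cases. Together with~(\ref{Y}) this yields
$$
F_{XX}=\frac{F_YY_X^2}{Y}\Bigl(\frac{YF_{YY}}{F_Y}+\frac{YY_{XX}}{Y_X^2}\Bigr)>0.
$$

{\bf Step 2.} Define $\ell>0$ by $\sinh\ell=\cot\varphi$, so that $X=\coth\ell$ and $d\ell=-d\varphi/\sin\varphi$. Set $f(\ell)=J\sinh\ell\;F(\coth\ell)$, where $F$ is viewed as a function of $X$. Since $\theta'=J/(m\sin^2\varphi)$, equation~(\ref{first}) becomes
$$
\Bigl(\frac{d\ell}{d\theta}\Bigr)^2=\frac1{f^2}-1.
$$
By Step 1, $f''-f=JF_{XX}/\sinh^3\ell>0$.

As $y$ runs from $0$ to $T/2$, the angle $\theta$ increases by $\pi$. Meanwhile $\ell$ runs once through an interval $[\ell_1,\ell_2]$, strictly monotonically by analyticity. We have $f=1$ at both endpoints. The function $f$ is strictly convex, so it has a unique minimum $f_0\in(0,1)$ in the interior. Integrating $f''>f$ from the minimum point gives $f'^2>f^2-f_0^2$ at all other points. Therefore
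$$
\pi=\int_{\ell_1}^{\ell_2}\frac{f\,d\ell}{\sqrt{1-f^2}}<2\int_{f_0}^1\frac{f\,df}{\sqrt{(1-f^2)(f^2-f_0^2)}}=\pi,
$$
a contradiction.
\end{proof}

\begin{lemma}
\label{key}
If $\gamma$ is a $t$-monotone critical point of $\EE_t$ and $0<\EE_t(\gamma)<e_1$, then $(\partial_t\EE_t)(\gamma)<0$.
\end{lemma}
\begin{proof}
This is clear for $\gamma_\circ$. By Lemma~\ref{list} we may therefore assume that Lemma~\ref{turn} applies. Vary $t$ and $\gamma$ simultaneously, with velocities
$$
\dot t=1-t,\qquad\dot\gamma=\tfrac12\bigl(|h|^2z,\,-|z|^2h\bigr).
$$
Since $\gamma$ is critical, the derivative of the energy equals $(1-t)\partial_t\EE_t$. The phases do not change, and
$$
\dot u=u(1-u),\qquad\dot\varphi=-\tfrac12\sin\varphi\cos\varphi,\qquad\frac{\dot m}{m}=-1+\frac{3u}2.
$$
Denote the four terms in~(\ref{split}) by $U$, $Q_\varphi$, $Q_\xi$, $Q_\theta$. Their logarithmic derivatives are $u/2$, $-u/2$, $u/2$ and $-1+u/2$ respectively. Using $Q_\varphi+Q_\xi+Q_\theta-U=C$, we obtain
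\begin{equation}
\label{Pohozaev}
(1-t)\,\partial_t\EE_t=\int\Bigl(u\Bigl(Q_\xi-\frac C2\Bigr)-(1-u)Q_\theta\Bigr)dy.
\end{equation}
If $P=0$, then $Q_\xi=0$. If $P>0$, then $Q_\xi=P^2/U=P\xi'$ is a decreasing function of $u$, and its integral equals $P\alpha$. In both cases Chebyshev's integral inequality, (\ref{moduli}) and Lemma~\ref{turn} give
$$
\int uQ_\xi\,dy\leqslant\frac{P\alpha}{T}\int u\,dy\leqslant\frac{P}{\sqrt3}\int u\,dy<\frac C2\int u\,dy.
$$
So the right-hand side of~(\ref{Pohozaev}) is negative.
\end{proof}

Finally, we identify the critical loops for $t=0$.

\begin{lemma}
\label{t0}
Let $\gamma\ne\gamma_\circ$ be a $0$-monotone critical point of $\EE_0$ with $0<\EE_0(\gamma)<e_1$. Then $|d\Phi_\gamma|^2=V_*$. In particular, $\EE_0(\gamma)=e_*$.
\end{lemma}
\begin{proof}
By Lemma~\ref{list}, $\gamma$ has type $1$ and $u$ is non-constant. Here $m=1$, and the Euler--Lagrange equations are
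\begin{equation}
\label{EL}
-z''+z=Vz,\qquad-h''=Vh,\qquad V=|d\Phi_\gamma|^2=2u+C.
\end{equation}
Equation~(\ref{first}) takes the form
$$
u'^2=4\bigl(u(1-u)(u+C)-P^2(1-u)-J^2u\bigr).
$$
The minimum $u_1$ and the maximum $u_2$ of the periodic function $u$ are simple roots of this cubic. Its leading coefficient is negative, so the third root $u_0$ is less than $u_1$. Hence
$$
u=u_2-(u_2-u_1)\sn^2(\omega y),\qquad\omega^2=u_2-u_0,\qquad\kappa^2=\frac{u_2-u_1}{u_2-u_0}.
$$
Since $u$ is monotone on $[0,T/2]$, we have $\omega T=2K$. Thus $V=\mathrm{const}-p_\kappa$, and after rescaling $z$ and $h$ are bounded solutions of~(\ref{Lame}).

The argument of $h$ increases by $2\pi$ over a period, so the spectral parameter of $h$ is $\mu$. If $z$ has no zeros, its rotation number is $\alpha$. Otherwise $z$ has one simple zero per period, and matching the derivatives at $\pm T/2$ in Definition~\ref{mon} shows that $\alpha=\pi$; so the rotation number is again $\alpha$. The spectral parameter of $z$ is therefore $\nu$. Indeed, the only other possibility is $1+\kappa^2$, for $\alpha=\pi$, and it is excluded because $z(0)\ne0$.

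Now~(\ref{EL}) gives $V=\hat\mu-p_\kappa$ and $\hat\mu-\hat\nu=1$. By Lemma~\ref{kappa}, $V=V_*$.
\end{proof}

\section{Proof of Proposition~\ref{prop}}
\label{final}

For a loop $\gamma$ and $r\geqslant0$ define the gradient step
$$
N_{t,r}\gamma=\frac{\gamma-r\nabla\EE_t(\gamma)}{|\gamma-r\nabla\EE_t(\gamma)|},
$$
where the modulus is taken pointwise. The gradient is tangent to $\mathbb{S}^3$, so the denominator is at least $1$. The map $N_{t,r}$ is continuous in all variables and fixes $\gamma_\circ$ and $\gamma_\bullet$.

If $t\leqslant t_0$ and $\EE_t(\gamma)\leqslant e_1$, then $\gamma$ and $\nabla\EE_t(\gamma)$ are uniformly bounded in $H^1$, hence in $C^0$. By Taylor's formula there is a constant $B$ such that, for all such $t$ and $\gamma$, we have $|\partial_t\EE_t(\gamma)|\leqslant B$ and
\begin{equation}
\label{Taylor}
\EE_{t+\eta}(N_{t,r}\gamma)\leqslant\EE_t(\gamma)+\eta\,\partial_t\EE_t(\gamma)-r\|\nabla\EE_t(\gamma)\|^2+B(\eta^2+r^2)
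\end{equation}
for $0\leqslant r\leqslant1$ and $0\leqslant\eta\leqslant t_0-t$.

{\bf Step 1.} We join $\gamma_\circ$ to $\gamma_\bullet$ by a path on which $\EE_0<e_1$. Consider loops $(\sqrt{1-|h|^2}\,e^{i\alpha y/T},h)$ and fix a small $\delta>0$. The path has three parts.
\begin{itemize}
\item[1)] Take $h=se^{2\pi iy/T}$ with $s$ decreasing from $1$ to $\delta$. The energy is $e_1-s^2(e_1-e_0)$.
\item[2)] Take $h=\delta((1-s)e^{2\pi iy/T}-s)$ with $0\leqslant s\leqslant1$. The energy is
$$
e_1-\delta^2\bigl((1-s)^2(e_1-e_0)+s^2e_1\bigr)+O(\delta^4).
$$
\item[3)] Take $h=-s$ with $s$ increasing from $\delta$ to $1$. The energy is $e_1(1-s^2)$.
\end{itemize}
Applying $R_0$, we get a path of $0$-monotone loops with the same endpoints, on which $\EE_0\leqslant L_0$ for some $L_0\in(L,e_1)$.

{\bf Step 2.} We lower this path to the level $L$. Fix $L'\in(e_*,L)$. By Lemma~\ref{t0} and the inequality $e_0<e_*$, no $0$-monotone critical point has energy in $[L',L_0]$. By Lemma~\ref{PS} there is $c>0$ such that $\|\nabla\EE_0\|^2\geqslant c$ on all $0$-monotone loops with energy in this interval.

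Choose $r\in(0,1]$ with $Br\leqslant c/2$ and $Br^2\leqslant L-L'$. By~(\ref{Taylor}) and Lemma~\ref{rearr}, the map $R_0N_{0,r}$ lowers the energy of each such loop by at least $rc/2$. It sends loops of energy below $L'$ to loops of energy at most $L$. After finitely many iterations we obtain a path $\gamma_{0,s}$ of $0$-monotone loops from $\gamma_\circ$ to $\gamma_\bullet$ with $\EE_0\leqslant L$.

{\bf Step 3.} We continue the path in $t$. There is $A\geqslant1$ such that
\begin{equation}
\label{A}
\partial_t\EE_t(\gamma)-A\|\nabla\EE_t(\gamma)\|^2\leqslant-\frac1A
\end{equation}
whenever $t\leqslant t_0$, $\gamma$ is $t$-monotone and $L/2\leqslant\EE_t(\gamma)\leqslant L$. Otherwise, take a counterexample $(t_n,\gamma_n)$ for each $A=n$. Since $\partial_t\EE_t$ is bounded, the gradients tend to zero. Lemma~\ref{PS} then produces a $t$-monotone critical point with energy in $[L/2,L]$ and $\partial_t\EE_t\geqslant0$. This contradicts Lemma~\ref{key}.

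Choose $\eta_0>0$ so small that
$$
A\eta_0\leqslant1,\qquad B(1+A^2)\eta_0\leqslant\frac1A,\qquad\Bigl(B+\frac1A\Bigr)\eta_0\leqslant\frac L2.
$$
Suppose that the sweepout has been constructed over $[0,t]$. For $0\leqslant\eta\leqslant\min\{\eta_0,t_0-t\}$ set
$$
\gamma_{t+\eta,s}=R_{t+\eta}N_{t,A\eta}\gamma_{t,s}.
$$
This is a continuous extension by $(t+\eta)$-monotone loops, with the correct endpoints. If $\EE_t(\gamma_{t,s})\geqslant L/2$, then by~(\ref{Taylor}) and~(\ref{A}) the energy does not increase. Otherwise it increases by at most $L/2$. In both cases it stays at most $L$. Since $\eta_0$ does not depend on $t$, we reach $t_0$ in finitely many steps. This proves Proposition~\ref{prop}, and with it inequality~(\ref{main}). \qed

\section{The case of equality and dependence on the moduli}
\label{equality}

\begin{proof}[End of the proof of Theorem~\ref{MainTheorem}]
By Lemma~\ref{attained}, the metric~(\ref{metric}) attains the bound. Conversely, let $g=\rho g_0$ satisfy $\Lambda_1(\TT_{a,b},g)=2\pi e_*$, and let $t_0$ be given by Lemma~\ref{balance}. Apply that lemma to the sweepouts of Proposition~\ref{prop} with $L=L_n\to e_*$. We obtain maps $G_{w_n}\circ\Phi_{S_{\tau_n}\gamma_n}$ of mean zero, where $t_n=|w_n|^2\leqslant t_0$, the loop $\gamma_n$ is $t_n$-monotone and $\EE_{t_n}(\gamma_n)\leqslant L_n$.

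Pass to a subsequence such that $w_n\to w$, $\tau_n\to\tau$, and $\gamma_n\to\gamma$ uniformly and weakly in $H^1$. Put $t=|w|^2$. The map $\Psi=G_w\circ\Phi_{S_\tau\gamma}$ has mean zero, so
$$
e_*\leqslant\EE_t(\gamma)\leqslant\liminf\EE_{t_n}(\gamma_n)\leqslant\limsup\EE_{t_n}(\gamma_n)\leqslant e_*.
$$
Therefore $\gamma_n\to\gamma$ strongly, and $\gamma$ is $t$-monotone. Moreover, the coordinates of $\Psi$ are first eigenfunctions of $g$, that is, $\Delta_{g_0}\Psi=\lambda_1\rho\Psi$. Since $|\Psi|=1$, the map $\Psi$ is harmonic and $\lambda_1\rho=|d\Psi|^2$.

In particular, the energy~(\ref{energy}) is stationary with respect to both $\gamma$ and $w$. So $\gamma$ is a critical point of $\EE_t$. If $t>0$, then also $\partial_t\EE_t(\gamma)=0$, contrary to Lemma~\ref{key}. Hence $w=0$. As $e_*>e_0$, we have $\gamma\ne\gamma_\circ$, and Lemma~\ref{t0} gives $\lambda_1\rho=V_*(y-\tau)$.
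\end{proof}

\begin{proof}[Proof of Theorem~\ref{monotone}]
The lower bound is the inequality $e_*>e_0$. Fix $a$. By the proof of Lemma~\ref{kappa}, the function $K^2(\mu-\nu)$ has positive derivative in $\kappa$ and tends to $\pi^2(1-a^2)$ as $\kappa\to0$. So $\kappa$ is a smooth function of $b$, and $\kappa\to0$ as $b\to\sqrt{1-a^2}$. In this limit $\Lambda(a,b)=2\pi T\hat\mu\to4\pi^2/\sqrt{1-a^2}$.

It remains to prove monotonicity. Consider
$$
\gamma_*(y)=\omega\bigl(f_\nu(\omega y),f_\mu(\omega y)\bigr).
$$
By~(\ref{Hermite}), $|\gamma_*|^2=\omega^2(\mu-\nu)=1$. This loop satisfies the two differential equations in~(\ref{EL}) with $V=V_*$. Hence it is a critical point of $\EE_0$ with energy $e_*$. It is $0$-monotone of type $1$ with non-constant $\varphi$, so $C>0$ by Lemma~\ref{turn}.

After reparametrizing loops by $[0,1]$, the space $\LL$ no longer depends on $T$, and the energy becomes $T\int_0^1|z|^2+T^{-1}\int_0^1|\gamma'|^2$. The critical loop depends smoothly on $T$. Differentiating its energy and returning to the original parameter, we get
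$$
\frac{de_*}{dT}=\frac1T\int_0^T\bigl(u-|\gamma_*'|^2\bigr)dy=-C<0.
$$
Thus $\Lambda(a,b)$ is strictly decreasing in $b$, and the upper bound follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Coron} J.-M. Coron, The continuity of the rearrangement in $W^{1,p}(\mathbb{R})$. {\em Ann. Scuola Norm. Sup. Pisa} {\bf 11} (1984), 57--85.

\bibitem{Eastham} M. S. P. Eastham, {\em The spectral theory of periodic differential equations}. Scottish Academic Press, 1973.

\bibitem{EI} A. El Soufi, S. Ilias, Immersions minimales, premi\`ere valeur propre du laplacien et volume conforme. {\em Math. Ann.} {\bf 275} (1986), 257--267.

\bibitem{EIR} A. El Soufi, S. Ilias, A. Ros, Sur la premi\`ere valeur propre des tores. {\em S\'emin. Th\'eor. Spectr. G\'eom.} {\bf 15} (1996--1997), 17--23.

\bibitem{GKL} A. Girouard, M. Karpukhin, J. Lagac\'e, Continuity of eigenvalues and shape optimisation for Laplace and Steklov problems. {\em Geom. Funct. Anal.} {\bf 31} (2021), 513--561.

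\bibitem{Hersch} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes. {\em C. R. Acad. Sci. Paris} {\bf 270} (1970), A1645--A1648.

\bibitem{KLO} C.-Y. Kao, R. Lai, B. Osting, Maximization of Laplace--Beltrami eigenvalues on closed Riemannian surfaces. {\em ESAIM Control Optim. Calc. Var.} {\bf 23} (2017), 685--720.

\bibitem{Ka} M. Karpukhin, Upper bounds for the first eigenvalue of the Laplacian on non-orientable surfaces. {\em Int. Math. Res. Not.} (2016), no. 20, 6200--6209.

\bibitem{KNPP} M. Karpukhin, N. Nadirashvili, A. Penskoi, I. Polterovich, Conformally maximal metrics for Laplace eigenvalues on surfaces. arXiv:2003.02871.

\bibitem{KS} M. Karpukhin, D. Stern, Min-max harmonic maps and a new characterization of conformal eigenvalues. arXiv:2004.04086.

\bibitem{LY} P. Li, S.-T. Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces. {\em Invent. Math.} {\bf 69} (1982), 269--291.

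\bibitem{MR} S. Montiel, A. Ros, Minimal immersions of surfaces by the first eigenfunctions and conformal area. {\em Invent. Math.} {\bf 83} (1986), 153--166.

\bibitem{Morozov} E. Morozov, Rotationally symmetric critical metrics for Laplace eigenvalues on tori in a conformal class. arXiv:2601.19196.

\bibitem{Nadirashvili} N. Nadirashvili, Berger's isoperimetric problem and minimal immersions of surfaces. {\em Geom. Funct. Anal.} {\bf 6} (1996), 877--897.

\bibitem{NS} N. Nadirashvili, Y. Sire, Conformal spectrum and harmonic maps. {\em Mosc. Math. J.} {\bf 15} (2015), 123--140.

\bibitem{DLMF} F. W. J. Olver et al. (eds.), {\em NIST handbook of mathematical functions}. Cambridge University Press, 2010.

\bibitem{Petrides} R. Petrides, Existence and regularity of maximal metrics for the first Laplace eigenvalue on surfaces. {\em Geom. Funct. Anal.} {\bf 24} (2014), 1336--1376.

\bibitem{Ros} A. Ros, Minimal immersions by first eigenfunctions of Riemann surfaces with large conformal automorphism groups. The Klein quartic. arXiv:2610.25592.

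\bibitem{WW} E. T. Whittaker, G. N. Watson, {\em A course of modern analysis}, 4th ed. Cambridge University Press, 1927.

\bibitem{YY} P. C. Yang, S.-T. Yau, Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds. {\em Ann. Scuola Norm. Sup. Pisa} {\bf 7} (1980), 55--63.

\end{thebibliography}
\end{document}
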